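\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}{Algorithm}
\newcommand{\tO}{\tilde O}
\newcommand{\CONGEST}{\ensuremath{\mathsf{CONGEST}}}
\newcommand{\cP}{\mathcal P}
\newcommand{\dn}[1]{#1^{\downarrow}}
\DeclareMathOperator{\ctr}{ctr}
\DeclareMathOperator{\key}{key}
\DeclareMathOperator{\bag}{bag}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\poly}{poly}

\title{Distributed Edge Connectivity in Cube-Root Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a network without parallel edges can compute its edge connectivity $\lambda$ exactly, together with a cut of that size, in $\tO((nD)^{1/3}+D)$ rounds of the \CONGEST{} model with high probability. Here $n$ is the number of nodes and $D$ is the diameter. The best previous bound was $\tO(\sqrt n+D)$ [Dory, Efron, Mukhopadhyay, Nanongkai, STOC'21]. Ours is polynomially smaller whenever $D\le n^{1/2-\epsilon}$, and for $D\ge\log n$ it matches a lower bound of [Ghaffari, Kuhn, DISC'13] up to polylogarithmic factors. More precisely, with minimum degree $\delta$ the running time is $\tO(D+\min\{\lambda D,\sqrt{n/\delta}\})$, and for $D\ge\log n$ this is tight in all four parameters.

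The main ingredient is an $\tO(\lambda D)$-round algorithm, which also works with positive integer weights. It answers a question of [Daga, Henzinger, Nanongkai, Saranurak, STOC'19] and improves the $(\lambda D)^{O(\lambda)}$ bound of [Parter, DISC'19]. First, we show that connected subgraphs that are slow to communicate in can be merged, at little risk to a fixed small cut, into larger ones that are fast. Second, we use these merges to pack spanning trees that support fast subtree computations. Finally, we show that such computations suffice to find the smallest cut that crosses a tree at most twice.
\end{abstract}

\section{Introduction}

The edge connectivity $\lambda$ of a graph is the size of a smallest edge set whose deletion disconnects it. Such a set is a \emph{min-cut}. We ask how quickly a network can find its own min-cut in the \CONGEST{} model, where neighbors exchange $O(\log n)$ bits per round. At the end, each node must know $\lambda$ and its incident edges in one common min-cut. We write $n$ for the number of nodes, $D$ for the diameter and $\delta$ for the minimum degree. The notations $\tO$, $\tilde\Omega$ and $\tilde\Theta$ suppress polylogarithmic factors in $n$.

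The first $\tO(\sqrt n+D)$-round algorithms gave approximations \cite{GK13,NS14}. Daga, Henzinger, Nanongkai and Saranurak \cite{DHNS19} gave the first exact algorithm that is sublinear for every $\lambda$. It takes $\tO(n^{1-1/353}D^{1/353}+n^{1-1/706})$ rounds on simple graphs. Ghaffari, Nowicki and Thorup \cite{GNT20} reduced this to $\tO(n^{0.8}D^{0.2}+n^{0.9})$. Dory, Efron, Mukhopadhyay and Nanongkai \cite{DEMN21} then reached $\tO(\sqrt n+D)$, even with weights. Ghaffari and Zuzic \cite{GZ22} obtained the same worst-case bound with an algorithm that is faster on networks with good shortcuts, such as planar ones. For small cuts, Pritchard and Thurimella \cite{PT11} handle $\lambda\le2$ in $O(D)$ rounds, and Parter \cite{Par19} takes $(\lambda D)^{O(\lambda)}$ rounds in general.

The bound $\tO(\sqrt n+D)$ is nearly optimal for weighted graphs and for multigraphs \cite{DHK12,GK13}. For simple graphs of small diameter, no matching lower bound was known. What Ghaffari and Kuhn prove for simple graphs is $\tilde\Omega(D+\sqrt{n/\lambda})$, on networks of diameter $\tO(1+\lambda^{-1}\sqrt{n/\lambda})$ \cite[Theorem 6.4]{GK13}; see also the discussion in \cite{Par19}. Daga et al.\ \cite{DHNS19} asked for the tight bound on simple graphs and suggested that it might be $\tilde\Theta(\sqrt n+D)$. They also asked whether one can test $\lambda\le k$ in $\poly(k,D,\log n)$ rounds. As far as we know, both questions have remained open.

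\paragraph{Our Contributions.}
We answer both. Simple graphs turn out to be polynomially easier than weighted ones.

\begin{theorem}\label{thm:main}
There is a randomized \CONGEST{} algorithm that, on every simple graph, w.h.p.\ computes $\lambda$ and a min-cut in
\[
\tO\bigl(D+\min\{\lambda D,\sqrt{n/\delta}\}\bigr)\ \subseteq\ \tO\bigl((nD)^{1/3}+D\bigr)
\]
rounds. It needs no prior knowledge of $\lambda$.
\end{theorem}

\begin{theorem}\label{thm:weighted}
With edge weights in $\{1,\dots,\poly(n)\}$, a cut of minimum weight $\lambda$ can be computed w.h.p.\ in $\tO(D+\min\{\lambda D,\sqrt n\})$ rounds. For any $k\ge1$, whether $\lambda\le k$ can be decided w.h.p.\ in $\tO(kD)$ rounds.
\end{theorem}

The $\sqrt n$ term in Theorem~\ref{thm:weighted} is due to \cite{DEMN21}; the $\lambda D$ term is new. When $D\ge\log n$, the next theorem shows that both min-cut bounds are optimal up to polylogarithmic factors. It is a parametrized form of the Ghaffari--Kuhn construction.

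\begin{theorem}\label{thm:lower}
There is a constant $c_0$ with the following property. Let $1\le\lambda\le\delta$ and $c_0\le D\le n/(c_0\delta)$. Consider the simple $n$-node graphs with diameter at most $D$, minimum degree at least $\delta$, and edge connectivity $\lambda$ or $\lambda+1$. Computing their edge connectivity with success probability $2/3$ requires
\[
\Omega\Bigl(D+\frac{\min\{\lambda D,\sqrt{n/\delta}\}}{n^{O(1/D)}\log^2n}\Bigr)
\]
rounds. For weighted graphs, $1\le\lambda\le\poly(n)$ and $c_0\le D\le n/c_0$, the same holds with $\sqrt n$ in place of $\sqrt{n/\delta}$.
\end{theorem}

The condition $D=O(n/\delta)$ holds in every connected simple graph. Taking $\lambda=\delta=\lceil(n/D^2)^{1/3}\rceil$, we conclude that for $D\ge\log n$ the complexity of edge connectivity in simple graphs is
\[
\tilde\Theta\bigl((nD)^{1/3}+D\bigr).
\]
For smaller diameters, a gap of $n^{O(1/D)}$ remains.

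Like the earlier exact algorithms, ours follows Karger's plan \cite{Kar00}: pack a few minimum spanning trees (MSTs), one of which crosses a min-cut at most twice, and search each tree. There are three obstacles to doing this in $o(\sqrt n)$ rounds.
\begin{enumerate}[label=(\roman*)]
\item Even one MST costs $\tilde\Omega(\sqrt n)$ rounds \cite{PR00,DHK12}. The fragments of Bor\r{u}vka's algorithm can be long and thin, and too many of them may compete for the same short routes.
\item The known algorithms for searching a tree \cite{DEMN21,GZ22} also pay $\tO(\sqrt n+D)$ in the worst case to communicate within the subgraphs that they create.
\item An $\tO(\lambda D)$ bound is of no use when $\lambda$ is large.
\end{enumerate}

For the first obstacle, we observe that we do not need the whole MST. We may merge any fragments that lie on the same side of the min-cut. We divide a BFS tree into a binary hierarchy of \emph{cells}, of which a cut of size $k$ splits only $O(k\log n)$. If every cell is declared \emph{open} with probability $1/\tO(k)$, then probably no open cell is split, and fragments can safely merge through open cells. A fragment that competes with others for many cells is likely to find an open one among them and merge with a competitor. We show that, after a suitable clustering, each fragment is covered by $\tO(k)$ cells that it may use, while each cell serves only $O(\log n)$ clusters. The clustering uses the random shifts of Miller, Peng and Xu \cite{MPX13}, in a discrete form as in \cite{FGV21}. The resulting routes are low-congestion shortcuts in the sense of \cite{GH16,HIZ16}. The new point is that we change the fragments in order to make good shortcuts exist.

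For the second obstacle, we show that a tree built by such merges supports fast sums over subtrees and root paths, even after deleting any set of its edges. We then search the tree using only these sums and messages between neighbors. The search uses the monotonicity and majority properties found by Mukhopadhyay and Nanongkai \cite{MN20} (see also \cite{GMW21}). It also uses the observation of \cite{DEMN21,GZ22} that two tree paths either have an edge between them or can be optimized separately. To pair up paths we use sampled edges and the XOR technique of \cite{PT11}.

For the third obstacle, we use known ideas. As in \cite{DHNS19,GNT20}, a simple graph of large minimum degree can be contracted. The star contraction of Apers et al.\ \cite{AEG22} leaves $\tO(n/\delta)$ stars, and fragments made of stars communicate in $\tO(D+\sqrt{n/\delta})$ rounds.

\section{Preliminaries}

\paragraph{Model.}
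The network is a connected graph $G=(V,E)$ with $n\ge2$ nodes. Nodes have distinct $O(\log n)$-bit IDs, private random bits and unlimited local computation. Initially they know only their incident edges and the weights $w(e)\in\{1,\dots,\poly(n)\}$ of these edges. In a simple graph all weights are $1$. Weights affect neither bandwidth nor the diameter. In $O(D)$ rounds the nodes build a BFS tree $T_0$ and learn $n$, $\delta$ and a $2$-approximation of $D$.

An event holds \emph{with high probability} (w.h.p.) if it fails with probability at most $n^{-c}$, for any prescribed constant $c$. Every subroutine runs for a number of rounds fixed in advance by its stated bound. We use polynomially many w.h.p.\ events, so w.h.p.\ they all hold.

\paragraph{Notations.}
For disjoint $A,B\subseteq V$, let $w(A,B)$ be the total weight of the edges between them. A \emph{cut} is a partition of $V$ into two nonempty sides, and its weight is the weight of the edges between them. A pair of nodes \emph{crosses} the cut if they lie on different sides. A \emph{word} is a string of polylogarithmically many bits, so it passes over an edge in $\tO(1)$ rounds.

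\begin{definition}
In an \emph{aggregation} over a partition of $V$, each node holds a word or nothing, and must learn the $\oplus$-sum of the words in its part. Here $\oplus$ is an associative and commutative operation on words. The partition is \emph{$\tau$-fast} if the nodes can carry out any aggregation over it in $\tau$ rounds.
\end{definition}

Broadcasting from one node in each part is an aggregation. We name each part by its smallest ID.

A set $E_0\subseteq E$ and a list of partitions generate an \emph{overlay}. This is the graph on $V$ in which two nodes are adjacent if they are joined by an edge of $E_0$, or lie in a common part of one of the partitions. The following routine fact is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:overlay}
Let an overlay be generated by a set of edges known to their endpoints and by $q$ partitions that are $\tau$-fast. If its components have diameter at most $h$, where $h\ge1$ is known, then the partition into components is $\tO(h(1+q\tau))$-fast.
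\end{lemma}

\paragraph{Organization of this paper.}
Algorithm~\ref{alg:overview} gives an outline. Section~\ref{sec:cluster} presents the clustering, Section~\ref{sec:trees} builds the trees, and Section~\ref{sec:search} searches them. Section~\ref{sec:together} proves the upper bounds and Section~\ref{sec:lower} the lower bound.

\begin{algo}[High-level overview]\label{alg:overview}
For $k=1,2,4,\dots$, until a cut of weight at most $k$ is found, repeat the following trial $O(\log n)$ times.
\begin{enumerate}[nosep]
\item Sample the edges at rate $\min\{1,\Theta(\log n)/k\}$.
\item Greedily pack $O(\log^2n)$ trees in the sample. Build each tree by Bor\r{u}vka's algorithm, with extra merges that are unlikely to cross a fixed min-cut.
\item For each tree, search the cuts of $G$ that it crosses at most twice.
\end{enumerate}
\end{algo}

\paragraph{Previously known results.}
We use two theorems as black boxes.

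\begin{theorem}[\cite{Kar99}]\label{thm:karger}
Let a multigraph have edge connectivity $\lambda$. Keep each edge independently with probability $q\ge\min\{1,c_1\ln n/\lambda\}$, for a large enough constant $c_1$. Then w.h.p.\ every cut retains between $0.9q$ and $1.1q$ times its number of edges.
\end{theorem}

\begin{theorem}[\cite{KS92,Raz92}]\label{thm:disj}
Two parties holding $x,y\in\{0,1\}^N$ must exchange $\Omega(N)$ bits to decide with probability $2/3$ whether $x_i=y_i=1$ for some $i$, even with public randomness.
\end{theorem}

\section{Graph Clustering}\label{sec:cluster}

In this section we merge connected pieces into clusters that communicate quickly. The diameter of the clusters will not depend on the diameter of the pieces, so the procedure can be repeated without loss.

Number the nodes $0,\dots,n-1$ in a preorder of $T_0$, which takes $O(D)$ rounds. Let $L=\lceil\log_2n\rceil$. For $0\le j\le L$, the \emph{cells of level $j$} are the classes of nodes whose numbers $i$ have the same value of $\lfloor i/2^j\rfloor$. Cells of different levels count as different even if they are equal as sets. They form a hierarchy with $V$ at the top and single nodes at the bottom, in which each cell has at most two children. A cut \emph{splits} a cell if the cell has nodes on both sides.

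\begin{lemma}\label{lem:cells}
The partition into cells of any one level is $\tO(D)$-fast. A cut of weight at most $k$ splits at most $2kL$ cells.
\end{lemma}
\begin{proof}
Say that a cell \emph{uses} the edges of the smallest subtree of $T_0$ that connects it. It uses the edge above $v$ exactly when it has nodes both inside and outside the subtree of $v$. That subtree is an interval of the preorder, so each edge is used by at most two cells per level, and its endpoints know which. All cells of a level can therefore convergecast and broadcast in their subtrees at the same time.

A split cell uses an edge of the cut. There are at most $k$ such edges, and cells of level $0$ are never split.
\end{proof}

A \emph{layer} is a partition obtained by fixing a level, choosing at most one subset of each cell of that level, and leaving all other nodes as singletons. Each node knows whether it was chosen. By Lemma~\ref{lem:cells}, a layer is $\tO(D)$-fast. A \emph{virtual edge} is a pair of nodes that need not be adjacent in $G$.

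\begin{theorem}\label{thm:cluster}
Let $0<p\le1$. Let $\Lambda$ be an overlay generated by edges of $G$ and $\tO(1)$ layers, whose components, called \emph{pieces}, have diameter $\tO(1/p)$. Declare each cell \emph{open} independently with probability $p$. In $\tO(D/p)$ rounds we can add $O(\log^2n)$ layers to $\Lambda$, obtaining an overlay $\Lambda'$, and choose virtual edges, so that w.h.p.:
\begin{enumerate}[label=(\alph*),nosep]
\item Each component of $\Lambda'$, called a \emph{cluster}, is a union of pieces. The virtual edges join the pieces of each cluster into a tree of diameter $O(\log n)$.
\item The virtual edges are partitioned into stars. Each star lies in an open cell, and there is at most one star for each cell.
\item Each cluster has diameter $O(p^{-1}\log^2n)$ in $\Lambda'$. The hidden constant does not depend on $\Lambda$.
\end{enumerate}
\end{theorem}

\begin{algo}[Clustering]\label{alg:cluster}
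Two pieces are neighbors if some open cell meets both. Let $d(\cdot,\cdot)$ be the resulting distance between pieces, possibly infinite.
\begin{enumerate}
\item Each piece $Q$ independently draws an integer $\sigma_Q\ge0$ with $\Pr[\sigma_Q\ge i]=2^{-i}$ for all $i\ge0$.
\item Each piece $P$ computes
\[
\key(P)=(m(P),\ctr(P))=\max_Q\ (\sigma_Q-d(Q,P),\,Q).
\]
The order is lexicographic, and pieces are compared by name. Nodes inherit these values from their piece.
\item Each cell $X$ computes the largest key $\key(X)$ among its nodes, and a node $z_X$ that attains it. Let $m(X)$ be the first coordinate of $\key(X)$.
\item Each piece $P$ with $\ctr(P)\ne P$ picks an open cell $X$ that meets $P$ and has $\key(X)=(m(P)+1,\ctr(P))$. It picks $u\in P\cap X$ and creates the virtual edge $uz_X$.
\item For \emph{every} cell $X$, open or not, and every piece $Q$, make the set
\[
Y(X,Q)=\{v\in X:\ \ctr(v)=Q,\ m(v)\ge m(X)-1\}
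\]
a clique of $\Lambda'$.
\end{enumerate}
\end{algo}

\subsection{Correctness of Algorithm~\ref{alg:cluster}}

W.h.p.\ all $\sigma_Q$ are at most $R=O(\log n)$, and then $0\le m(P)\le R$ for every piece. If an open cell $X$ meets $P$, the triangle inequality gives
\begin{equation}\label{eq:open}
\key(X)\le(m(P)+1,\ctr(P)).
\end{equation}

\begin{claim}\label{cl:tree}
Step 4 is well defined. The clusters are the sets of nodes with a common value of $\ctr$, and (a) and (b) hold.
\end{claim}
\begin{proof}
Let $Q=\ctr(P)\ne P$. Let $P'$ be the neighbor of $P$ on a shortest path to $Q$, and let $X$ be an open cell meeting $P$ and $P'$. Then $\key(X)\ge\key(P')\ge(m(P)+1,Q)$, so equality holds in \eqref{eq:open}.

Each virtual edge thus leads from $P$ to a piece with the same value of $\ctr$ and with $m$ larger by one. Following these edges, we reach $Q$ within $R$ steps. Both ends of $uz_X$ lie in $Y(X,Q)$, so this edge belongs to $\Lambda'$. No edge of $\Lambda'$ joins nodes with different values of $\ctr$. Finally, the virtual edges created for $X$ form a star centered at $z_X$.
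\end{proof}

\paragraph{Each cell serves few clusters.}
The next argument is standard for random shifts \cite{MPVX15,EN17}. It applies to closed cells as well as open ones.

\begin{claim}\label{cl:congestion}
W.h.p., for every cell $X$, only $O(\log n)$ of the sets $Y(X,Q)$ are nonempty.
\end{claim}
\begin{proof}
Fix the set of open cells, and fix $X$. Let $\xi_Q=\sigma_Q-\min_Pd(Q,P)$, where $P$ ranges over the pieces meeting $X$. Ignore the pieces $Q$ for which this distance is infinite. The $\xi_Q$ are independent and $\max_Q\xi_Q=m(X)$. If $Y(X,Q)\ne\emptyset$, then $\xi_Q\ge m(X)-1$.

Sort the pieces by decreasing $(\xi_Q,Q)$. Suppose there are at least $t$ of them. Condition on the identity of the $t$-th piece, on its value $\xi$, and on the set of $t-1$ pieces ahead of it. The values of those $t-1$ pieces are independent, and each is conditioned only to be at least $\xi$, or at least $\xi+1$. By memorylessness, each is at least $\xi+2$ with probability at least $1/4$. If this happens for one of them, then fewer than $t$ sets are nonempty. So $t$ or more sets are nonempty with probability at most $(3/4)^{t-1}$. Take $t=\Theta(\log n)$ and a union bound over the cells.
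\end{proof}

\paragraph{Each piece is covered by few cliques.}
Say that a cell $X$ is \emph{denied} to a piece $P$ if $X$ meets $P$ and $m(X)\ge m(P)+2$. If $X$ meets $P$ and is not denied to it, then $P\cap X\subseteq Y(X,\ctr(P))$, so $P\cap X$ is a clique of $\Lambda'$.

\begin{claim}\label{cl:denied}
W.h.p., fewer than $K=O(p^{-1}\log n)$ cells are denied to each piece.
\end{claim}
\begin{proof}
This time fix the shifts $\sigma_Q$, and reveal which cells are open gradually. Let $\mathcal S_i=\{P:m(P)\ge i\}$. A piece $P$ is in $\mathcal S_{i-1}$ exactly when $\sigma_P\ge i-1$, or some open cell meets both $P$ and a piece of $\mathcal S_i$.

Proceed in stages $i=\max_Q\sigma_Q,\dots,1,0$. In the first stage, $\mathcal S_i$ is determined by the shifts. In stage $i$, reveal one at a time the status of every unrevealed cell that meets a piece of $\mathcal S_i$. This determines $\mathcal S_{i-1}$. The next cell to reveal is always determined by the past, so it is open with conditional probability $p$. Cell $X$ is revealed in stage $m(X)$.

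Fix $P$. Among the cells that meet $P$, the denied ones have the largest values of $m(X)$, so they are revealed first. By \eqref{eq:open}, they are all closed. Hence, if $K$ or more cells are denied to $P$, then the first $K$ revealed cells that meet $P$ are all closed. This has probability at most $(1-p)^K$. A union bound over the pieces finishes the proof.
\end{proof}

\begin{claim}\label{cl:diam}
W.h.p., (c) holds.
\end{claim}
\begin{proof}
Fix a piece $P$. For $v\in P$, take the highest cell that contains $v$ and is not denied to $P$. It exists because the cell $\{v\}$ is not denied. This cell is either the top cell or a child of a denied cell. By Claim~\ref{cl:denied}, $P$ is therefore covered by at most $2K$ cliques of $\Lambda'[P]$.

The graph $\Lambda'[P]$ is connected, since it contains $\Lambda[P]$. A shortest path in it has at most two nodes in any clique, so its diameter is less than $4K$. By Claim~\ref{cl:tree}, two nodes of a cluster are joined through at most $2R+1$ pieces. The cluster thus has diameter at most $4K(2R+1)=O(p^{-1}\log^2n)$.
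\end{proof}

\subsection{Distributed Implementation of Algorithm~\ref{alg:cluster}}

\begin{proof}[Proof of Theorem~\ref{thm:cluster}]
By Lemmas~\ref{lem:overlay} and~\ref{lem:cells}, aggregating over the pieces, or over the cells of each level in turn, takes $\tO(D/p)$ rounds. One node of each piece or cell makes its random choice and broadcasts it.

For Step 2, each piece starts with the key $(\sigma_P,P)$. In one iteration, each open cell finds the largest current key among its nodes and subtracts one from the first coordinate. Each piece then takes the maximum of its own key and those of the open cells that meet it. Since $d(\ctr(P),P)\le R$, the keys are correct after $R$ iterations. Steps 3 and 4 are aggregations of maxima.

For Step 5, each cell lists its nonempty sets $Y(X,Q)$ by repeatedly extracting the largest remaining name $Q$. By Claim~\ref{cl:congestion}, $O(\log n)$ extractions suffice. The $i$-th sets of the cells of level $j$ form a layer, so $O(\log^2n)$ layers contain all the new cliques. Claims~\ref{cl:tree} and~\ref{cl:diam} give (a)--(c).
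\end{proof}

\section{Fast Spanning Trees}\label{sec:trees}

In this section we build the trees that replace MSTs. They span $V$ and may contain virtual edges. For a rooted tree $T$ and $Z\subseteq V$, let $T-Z$ be the forest obtained by deleting the edge from each node of $Z$ to its parent. Every node counts as its own ancestor and descendant.

\begin{definition}
Let $\tau\ge D$. A rooted tree $T$ on $V$ is \emph{$\tau$-fast} if the following operations take $\tau$ rounds, for every set $Z$ whose members know that they are in it, and every associative and commutative $\oplus$. Each node $v$ starts with a word $x_v$.
\begin{itemize}[nosep]
\item \textsc{Up}: each node learns the $\oplus$-sum over its descendants in $T-Z$.
\item \textsc{Down}: each node learns the $\oplus$-sum over its ancestors in $T-Z$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:trees}
Let the edges of $G$ be totally ordered by words known to their endpoints, and let $T^*$ be the MST for this order.
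\begin{enumerate}[label=(\alph*)]
\item For $0<p\le1$, in $\tau=\tO(D/p)$ rounds we can w.h.p.\ build a $\tau$-fast tree that consists of a set $F\subseteq T^*$ and virtual edges. For a fixed cut of weight at most $k$, the probability that some virtual edge crosses it is $O(pk\log^2n)$.
\item Given a partition of $V$ into $N$ stars of $G$, in $\tau=\tO(D+\sqrt N)$ rounds we can w.h.p.\ build a $\tau$-fast tree that consists of a set $F\subseteq T^*$ and the edges of the stars.
\end{enumerate}
In both cases the edges of $F$ are known to their endpoints.
\end{theorem}

\subsection{From Merges to Fast Trees}

\begin{lemma}\label{lem:hierarchy}
Let $\tau\ge D$ and $s=O(\log n)$. Let $\cP_0,\dots,\cP_s$ be successively coarser $\tau$-fast partitions, from the singletons to $\{V\}$. Suppose that an edge set $F_i$ joins the parts of $\cP_{i-1}$ inside each part of $\cP_i$ into a tree of diameter $O(\log n)$. Suppose that $F_i$ consists either of edges of $G$, or of stars as in Theorem~\ref{thm:cluster}(b), and that each node knows its role in $F_i$. Then in $\tO(\tau)$ rounds the tree $T=\bigcup_iF_i$ can be rooted so that it is $\tO(\tau)$-fast.
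\end{lemma}
\begin{proof}
By Lemma~\ref{lem:cells}, in $\tO(D)$ rounds the center of every star can send one word to all its leaves, and can learn the aggregate of words held by its leaves.

\emph{Rooting.} Root $T$ at the root of $T_0$. Every part is a subtree of $T$, so it has a \emph{top} node. We find the tops for $i=s,\dots,0$. Given the tops for $\cP_i$, run a breadth-first search inside each part of $\cP_i$, on the tree formed by $F_i$ and the parts of $\cP_{i-1}$. Start from the part that contains the top. Each other part is first reached over a unique edge of $F_i$, whose endpoint is its top. Call the step in which a part is reached its \emph{rank}. There are $O(\log n)$ steps, each taking $\tO(\tau)$ rounds.

Now each node knows which edge or star leads to its parent. In a star, all leaves are children of the center, except possibly one that is its parent. So in $\tO(D)$ rounds every node can send one word to its children and learn the aggregate of words sent by its children.

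\emph{\textsc{Down}.} Let $a_i(v)$ be the sum over the ancestors of $v$ in $T-Z$ that lie in its part of $\cP_i$. Let $b_i(v)=1$ if $v$ is connected in $T-Z$ to the top of that part, and $b_i(v)=0$ otherwise. Thus $(a_0(v),b_0(v))=(x_v,1)$, and we want $a_s$.

If the $\cP_{i-1}$-part of $v$ has rank zero, the values for $i$ and $i-1$ agree. Otherwise let $t$ be the top of that part and $t'$ its parent. Then
\[
(a_i(v),b_i(v))=
\begin{cases}
(a_{i-1}(v)\oplus a_i(t'),\ b_i(t'))&\text{if }b_{i-1}(v)=1\text{ and }t\notin Z,\\
(a_{i-1}(v),\ 0)&\text{otherwise.}
\end{cases}
\]
For $i=1,\dots,s$, we evaluate this in order of increasing rank. Each rank needs one message from parents to children and one broadcast in the parts of $\cP_{i-1}$.

\emph{\textsc{Up}.} First compute the bits $b_i$ as above. Let $U(v)$ be the desired sum. Let $y_i(v)$ be the sum of $x_v$ and of $U(u)$ over the children $u$ of $v$ in $T-Z$ that lie outside the $\cP_i$-part of $v$. Thus $y_s=x$ and $y_0=U$. If $t$ is the top of a part of $\cP_{i-1}$, then $U(t)$ is the sum of $y_{i-1}(v)$ over the nodes $v$ of that part with $b_{i-1}(v)=1$.

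For $i=s,\dots,1$, we obtain $y_{i-1}$ from $y_i$ by handling the parts of $\cP_{i-1}$ in order of decreasing rank. When its turn comes, a part has heard from all parts attached below it by $F_i$, so its nodes know $y_{i-1}$. It computes $U(t)$. If its rank is positive and $t\notin Z$, it sends $U(t)$ to the parent of $t$.

Each operation takes $O(\log^2n)$ steps of $\tO(\tau)$ rounds.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:trees}}

A \emph{Bor\r{u}vka step} on a fast partition works as follows. Each part finds the smallest edge leaving it and tosses a fair coin. If it gets tails and the edge leads to a part with heads, it adds the edge to $F$ and joins that part. The smallest edge leaving \emph{any} set of nodes lies in $T^*$. Hence $F\subseteq T^*$, however the parts were formed.

While there are at least two parts, each is absorbed with probability $1/4$. So one step multiplies the expected value of (number of parts $-\,1$) by at most $3/4$. W.h.p.\ one part remains after $O(\log n)$ steps, and extra merges between the steps only help.

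\emph{Part (a).} We maintain an overlay whose components are the current parts and have diameter at most $h=O(p^{-1}\log^2n)$. It starts with no edges. In each of $O(\log n)$ phases, perform a Bor\r{u}vka step and add its edges to the overlay. The diameters are now at most $3h+2$. Then apply Theorem~\ref{thm:cluster}, with fresh random choices, to bring them back to at most $h$.

In total we add $O(\log^3n)$ layers. By Lemma~\ref{lem:overlay}, every partition that occurs is $\tO(D/p)$-fast. The nodes remember all earlier overlays, so Lemma~\ref{lem:hierarchy} applies.

A virtual edge can cross a cut only if a split cell is open in some phase. By Lemma~\ref{lem:cells}, this has probability at most $O(\log n)\cdot2kL\cdot p$.

\emph{Part (b).} Let $\cP_1$ consist of the stars, and perform $O(\log n)$ Bor\r{u}vka steps. We show by induction that each partition is $\tO(D+\sqrt N)$-fast. After a step, the new parts have diameter at most $5$ in the overlay generated by the old partition and the new edges. By Lemma~\ref{lem:overlay}, each new part can compute its name and count its stars.

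From then on it aggregates directly, as in \cite{KP98,GH16}. A part with at most $\sqrt N$ stars is spanned by a tree of $G$ of diameter at most $3\sqrt N$, and uses that tree. There are at most $\sqrt N$ other parts. They aggregate together over $T_0$ by pipelining, in $\tO(D+\sqrt N)$ rounds \cite{Pel00}. The bound therefore does not grow from step to step, and Lemma~\ref{lem:hierarchy} applies. \qed

\section{Min-Cut in a Fast Tree}\label{sec:search}

In this section we search a fast tree. Weights always refer to $G$; the tree only determines which cuts we examine.

\begin{theorem}\label{thm:search}
Given a $\tau$-fast tree $T$, in $\tO(\tau)$ rounds the nodes can compute a cut of $G$ and its weight. If some min-cut is crossed by at most two edges of $T$, the computed cut is w.h.p.\ a min-cut.
\end{theorem}

For a non-root node $v$, let $e_v$ be the tree edge to its parent and $\dn v$ its set of descendants. An edge of $G$ \emph{covers} $v$ if exactly one of its endpoints is in $\dn v$. Equivalently, the tree path between its endpoints contains $e_v$. Let $c(v)$ be the weight of the edges covering $v$, and $c(u,v)$ the weight of those covering both $u$ and $v$.

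The cut crossed only by $e_v$ has side $\dn v$ and weight $c(v)$. The cut crossed only by $e_u$ and $e_v$ has side $\dn u\triangle\dn v$ and weight
\[
\cut(u,v)=c(u)+c(v)-2c(u,v).
\]
The algorithm \emph{records} some of these values, along with the nodes that define them, and returns the smallest.

\subsection{Heavy Paths and Bags}

Depths and subtree sizes are computed by \textsc{Down} and \textsc{Up}. Taking $Z$ to be the nodes of even depth, and then of odd depth, lets parents and children communicate.

A child is \emph{heavy} if its subtree has more than half the nodes of its parent's subtree. The edges above heavy children partition $V$ into \emph{heavy paths}. The \emph{light depth} of a node is the number of its ancestors, other than the root, that are not heavy. It is at most $\log_2n$ and is constant on each heavy path.

The \emph{label} of $x$ lists, for each heavy path containing an ancestor of $x$, the name of that path and the depth of the lowest such ancestor. A label is one word, and all labels are computed by $O(\log n)$ calls of \textsc{Down}. The labels of $u$ and $x$ determine whether $x\in\dn u$. Every node sends its label to its neighbors in $G$.

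Let $v'$ be the heavy child of $v$, and put $\bag(v)=\dn v\setminus\dn{v'}$. If there is no heavy child, read $\dn{v'}=\emptyset$ and $c(v')=0$. The bags of the nodes of light depth $a$ are components of $T-Z$, where $Z$ consists of all nodes of light depth at most $a$. Handling one light depth at a time, all nodes can broadcast to their bags and aggregate over them in $\tO(\tau)$ rounds. Each node lies in $O(\log n)$ bags.

A \emph{segment} is a nonempty set of consecutive non-root nodes on a heavy path. Disjoint segments can broadcast, aggregate, and compute prefix and suffix sums simultaneously, again by \textsc{Up} and \textsc{Down}.

\begin{claim}\label{cl:one}
In $\tO(\tau)$ rounds every non-root node $v$ learns $c(v)$.
\end{claim}
\begin{proof}
We have
\[
c(v)-c(v')=w(\bag(v),V\setminus\dn v)-w(\bag(v),\dn{v'}).
\]
Using labels, each node of $\bag(v)$ determines what its own edges contribute to the right side. Aggregate over the bags and take suffix sums along heavy paths.
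\end{proof}

\subsection{Searching Pairs of Segments}

A \emph{pair} $(I,J)$ consists of two disjoint segments such that the edges $e_u$, for $u\in I\cup J$, lie on one path of $T$. Write $I=(u_1,\dots,u_a)$ and $J=(v_1,\dots,v_b)$, each numbered in the direction away from the other. Deleting $e_{u_i}$ splits $T$ into two components; let $A_i$ be the one that does not contain $J$. Define $B_j$ symmetrically. Then
\[
A_1\supset\dots\supset A_a,\qquad B_1\supset\dots\supset B_b,\qquad A_1\cap B_1=\emptyset,\qquad c(u_i,v_j)=w(A_i,B_j).
\]
The set $A_i\setminus A_{i+1}$ is the bag of the higher of $u_i$ and $u_{i+1}$, and likewise for $J$. Membership in all these sets can be tested with labels.

The \emph{matrix} of the pair is $M(i,j)=\cut(u_i,v_j)$. For $i\le i'$ and $j\le j'$, expanding the definition gives
\begin{equation}\label{eq:monge}
M(i,j)+M(i',j')-M(i,j')-M(i',j)=-2\,w(A_i\setminus A_{i'},\,B_j\setminus B_{j'})\le0.
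\end{equation}

\begin{definition}
A family of pairs is \emph{ready} if:
\begin{enumerate}[label=(\roman*),nosep]
\item all its segments are disjoint, and their nodes know the labels of the ends of both segments of their pair;
\item each pair knows the position and value of one entry of its matrix;
\item in $\tO(\tau)$ rounds, all pairs can simultaneously pass a word between their two segments, in either direction.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:pairs}
Given a ready family, in $\tO(\tau)$ rounds we can record a minimum entry of the matrix of every pair.
\end{lemma}
\begin{proof}
Suppose a pair knows one entry of row $i$. We have
\[
M(i,j+1)-M(i,j)=c(v_{j+1})-c(v_j)+2\,w(A_i,B_j\setminus B_{j+1}).
\]
Send the label of $u_i$ to $J$ and into its bags. The bags compute the last term, and prefix sums give $M(i,j)$ to every $v_j$. Columns are symmetric. By computing first a column and then a row, or the reverse, each pair can obtain any desired row or column in $\tO(\tau)$ rounds.

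Each pair computes its middle row $i^*$, finds a column $j^*$ that minimizes this row, and records the minimum of column $j^*$. If $i<i^*$ and $j>j^*$, or if $i>i^*$ and $j<j^*$, then \eqref{eq:monge} gives
\[
M(i,j)-M(i,j^*)\ge M(i^*,j)-M(i^*,j^*)\ge0.
\]
So it remains to search the two blocks $\{i<i^*,\,j<j^*\}$ and $\{i>i^*,\,j>j^*\}$.

Consider a nonempty block with rows $i,\dots,i'$ and columns $j,\dots,j'$. Call the edges of $G$ between $A_i\setminus A_{i'}$ and $B_j\setminus B_{j'}$ its \emph{links}. These two sets are unions of bags of the block's nodes. The endpoints of the links can recognize them from labels, so the pair can find out whether any exist.

If there is no link, \eqref{eq:monge} shows that any two rows of the block differ by a constant. The pair minimizes one row of the block, and then the corresponding column. This finds the minimum of the block, which it records.

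If there is a link, the pair computes one entry of the block, and the block becomes a pair of the next family. This family satisfies (i) and (ii). For (iii), a segment broadcasts its word to its bags, every link carries it across, and the other segment collects it from its bags by taking a maximum. Each node is in $O(\log n)$ bags, so each edge of $G$ carries $O(\log n)$ words. The cost of this does not depend on earlier iterations.

The number of rows halves in each iteration, so $O(\log n)$ iterations suffice.
\end{proof}

\subsection{Choosing the Pairs}

\begin{lemma}\label{lem:same}
In $\tO(\tau)$ rounds we can form $O(\log n)$ ready families such that any two non-root nodes on the same heavy path index an entry of one of the matrices.
\end{lemma}
\begin{proof}
For each $t=0,\dots,L$, group the non-root nodes of each heavy path by $\lfloor\mathrm{depth}/2^{t+1}\rfloor$. Split each group into $I$ and $J$ according to bit $t$ of the depth, and keep the pair if both are nonempty. Two nodes are separated in this way when $t$ is the highest bit in which their depths differ.

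The set $I\cup J$ is a segment, which gives (i) and (iii). One of $u_1,v_1$ is the heavy child of the other. So $M(1,1)$ is the weight of the edges leaving a single bag, which is one aggregation.
\end{proof}

For nodes on different heavy paths we use a set $E'\subseteq E$, later chosen at random. A non-root node is \emph{private to $f$} if $f$ is the only edge of $E'$ that covers it.

\begin{lemma}\label{lem:different}
Given $E'\subseteq E$, in $\tO(\tau)$ rounds we can form $O(\log^2n)$ ready families with the following property. Any two nodes that lie on different heavy paths and are private to the same edge index an entry of one of the matrices.
\end{lemma}
\begin{proof}
Claim~\ref{cl:one}, applied with weight $1$ on $E'$ and $0$ elsewhere, tells each node whether it is private.

\emph{Communication.} Each $f\in E'$ can send a word to its private nodes. Both endpoints of $f$ add the word to their inputs by XOR, and we run \textsc{Up} with XOR and $Z=\emptyset$. A node receives the XOR over the edges of $E'$ that cover it, so a private node receives the word of its own edge. In this way it learns the IDs and labels of the endpoints of that edge.

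Conversely, suppose that for each $f$ at most one of its private nodes holds a word, and that all other nodes hold zero. Run \textsc{Down} with XOR. The XOR of the results at the two endpoints of $f$ is the XOR over the nodes covered by $f$. Any private node covered by $f$ is private to $f$, so $f$ receives exactly the word intended for it.

\emph{Segments.} The \emph{type} of a node $v$ private to $f$ consists of its light depth and one bit, telling whether $\dn v$ contains the endpoint of $f$ with the smaller ID. Two nodes private to $f$ have the same type exactly when they lie on the same heavy path. Let $S(f,\alpha)$ be the smallest segment containing the nodes of type $\alpha$ that are private to $f$, if there are any.

The ends of $S(f,\alpha)$ are private to $f$, so $f$ covers the whole segment. It therefore contains no node that is private to another edge. If two segments intersect, one contains an end of the other. Hence the segments $S(f,\alpha)$ are pairwise disjoint. A node finds its segment by looking up the nearest private nodes at or above it, and at or below it, on its heavy path.

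\emph{Families.} Fix distinct types $\alpha,\beta$, where the light depth of $\alpha$ is at most that of $\beta$. Form the pair $(I,J)=(S(f,\alpha),S(f,\beta))$ for each $f$ that has both segments. The corresponding tree edges lie on the tree path of $f$. The top nodes of $I$ and $J$ can communicate through $f$, which gives (i) and (iii).

For (ii), let $t$ be the top of the heavy path containing $J$. Since $I$ is on a different heavy path of no larger light depth, it lies outside $\dn t$. Thus $v_1$ is the top node of $J$, and $B_1=\dn{v_1}$. Moreover, the tree path of $f$ runs from $v_1$ out of $\dn t$, so $f$ covers every node of this heavy path above $J$. No node there is private to another edge. Consequently each heavy path contains at most one of the segments $J$ of this family.

These heavy paths all have the same light depth, so the sets $B_1$ of different pairs are disjoint subtrees. Each $v_1$ broadcasts the label of $u_1$ in $B_1$ and sums up $w(A_1,B_1)$. This gives $M(1,1)$.
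\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:search}]
Record all values $c(v)$, and apply Lemma~\ref{lem:pairs} to the families of Lemma~\ref{lem:same}. Then, for each $t=0,\dots,\lceil\log_2w(E)\rceil$, repeat the following $O(\log n)$ times. Put each edge $f$ in $E'$ independently with probability $1-e^{-w(f)/2^t}$, and apply Lemma~\ref{lem:pairs} to the families of Lemma~\ref{lem:different}. Finally, broadcast the smallest recorded value with the labels of its one or two nodes. Each node then knows its side of that cut.

Every recorded value is the weight of its cut. Suppose some min-cut is crossed at most twice. We are done unless $\lambda<c(x)$ for all $x$, and $\lambda=\cut(u,v)$ for nodes $u,v$ on different heavy paths. In that case, $\cut(u,v)<c(v)$ gives $c(u)<2c(u,v)$, and symmetrically $c(v)<2c(u,v)$. So the edges covering $u$ or $v$ have total weight
\[
W=c(u)+c(v)-c(u,v)<3c(u,v).
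\]
Take $t$ with $c(u,v)\le2^t<2c(u,v)$. The probability that $u$ and $v$ are private to the same edge is
\[
\sum_{f\text{ covers }u\text{ and }v}\bigl(e^{w(f)/2^t}-1\bigr)e^{-W/2^t}\ \ge\ \frac{c(u,v)}{2^t}\,e^{-3}\ \ge\ \frac{e^{-3}}2.
\]
W.h.p.\ this happens in some repetition, and then a cut of weight $\lambda$ is recorded.
\end{proof}

\section{Putting Everything Together}\label{sec:together}

We now specify one trial of Algorithm~\ref{alg:overview} and prove Theorems~\ref{thm:main} and~\ref{thm:weighted}.

View an edge of weight $w(e)$ as $w(e)$ parallel copies. Keep each copy with probability $q=\min\{1,2c_1\ln n/k\}$, and call the resulting multigraph $H$. Each copy in $H$ has a \emph{load}, initially zero. For $t=1,\dots,r$, where $r=\Theta(\log^2n)$, do the following.
\begin{enumerate}[nosep]
\item Order the edges of $G$ by the smallest load among their copies. Put edges without a copy last, and break ties by IDs.
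\item Use Theorem~\ref{thm:trees} to build a fast tree $T_t$. Let $F_t$ be its set $F$.
\item For each edge of $F_t$ that has a copy, add one to the load of its least loaded copy.
\item Apply Theorem~\ref{thm:search} to $T_t$.
\end{enumerate}

We need two lemmas, both proved in Appendix~\ref{app}. The first is the usual analysis of greedy tree packing \cite{PST95,Kar00,Tho07}, which still works when only a subset of each MST is used. The second is the star contraction of \cite{AEG22}.

\begin{lemma}\label{lem:packing}
Suppose $k/2<\lambda\le k$, and fix a min-cut. W.h.p., some $F_t$ has at most two edges that cross it.
\end{lemma}

\begin{lemma}\label{lem:stars}
In a simple graph, in $O(1)$ rounds the nodes can partition themselves into stars of $G$, w.h.p.\ $O(n\log n/\delta)$ of them. If $\lambda<\delta$, then for any fixed min-cut, with probability $\Omega(1)$ no edge of a star crosses it.
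\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:weighted}]
Let $N_0=n/\delta$ for simple graphs and $N_0=n$ for weighted graphs. In a simple graph we also keep the cut around a node of minimum degree as a candidate. If $\lambda=\delta$, this candidate is a min-cut.

If $kD\le D+\sqrt{N_0}$, the trial uses Theorem~\ref{thm:trees}(a) with $p=1/(c_2kr\log^2n)$, for a large constant $c_2$. For a fixed cut of weight at most $k$, with probability at least $1/2$ no virtual edge of any of the $r$ trees crosses it.

Otherwise the trial uses Theorem~\ref{thm:trees}(b). In a simple graph the stars come from Lemma~\ref{lem:stars} and are drawn once per trial. In a weighted graph each node is its own star. Either way, a trial takes $\tO(\min\{kD,\,D+\sqrt{N_0}\})$ rounds.

The algorithm cannot stop while $k<\lambda$, because no cut has weight at most $k$. Consider the first $k\ge\lambda$, so that $k/2<\lambda\le k$, and fix a min-cut. Unless the minimum-degree candidate is already optimal, each trial has constant probability that no edge of any $T_t\setminus F_t$ crosses this cut. By Lemma~\ref{lem:packing}, some $T_t$ then crosses it at most twice, and Theorem~\ref{thm:search} finds a min-cut. W.h.p.\ one of the $O(\log n)$ trials succeeds. The algorithm returns the best cut found and stops.

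Only $O(\log n)$ values $k<2\lambda$ are tried, so the total time is $\tO(D+\min\{\lambda D,\sqrt{N_0}\})$. To decide whether $\lambda$ is at most a given threshold, stop after the first value of $k$ that is at least the threshold. Finally, in a simple graph $\lambda\le\delta$, and so
\[
\min\{\lambda D,\sqrt{n/\delta}\}\le(\lambda D)^{1/3}\bigl(\sqrt{n/\delta}\bigr)^{2/3}\le(nD)^{1/3}.\qedhere
\]
\end{proof}

\section{Lower Bound}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}. The construction and the simulation follow \cite{PR00,DHK12,GK13}. We give the details in order to cover all values of the parameters.

\paragraph{The graph.}
Put
\[
s=\delta+2,\qquad \ell=\bigl\lfloor\min\{\lambda D/8,\sqrt{n/s}\}\bigr\rfloor,\qquad \Gamma=\lfloor n/(s\ell)\rfloor-1\ge\ell-1.
\]
For large $c_0$, the number $\ell$ is at least a large constant. A \emph{tube} consists of cliques of size $s$ in columns $0,\dots,\ell-1$, with a perfect matching between consecutive cliques. Take tubes $0,\dots,\Gamma$, and add any leftover nodes to the first clique of tube $0$. All degrees exceed $\delta$, and any cut that splits a tube has at least $\delta+1\ge\lambda+1$ edges.

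Join each tube $i\ge1$ to tube $0$ by $\lambda$ distinct edges, the $j$-th of them inside column $\lfloor j\ell/\lambda\rfloor$, for $0\le j<\lambda$. Given $x,y\in\{0,1\}^{\Gamma-1}$, join tube $i<\Gamma$ to tube $0$ by one more edge in the first column if $x_i=0$, and by one more in the last column if $y_i=0$. Tube $\Gamma$ always gets exactly one extra edge.

Next let $h=\min\{\lfloor D/8\rfloor,\lceil\log_2n\rceil\}$ and $b=\lceil n^{1/h}\rceil$. Pick a node $z_j$ in each column $j$ of tube $0$. For $j\ge1$, let $j'$ be obtained by zeroing the last nonzero base-$b$ digit of $j$. Add the \emph{highway} edge $z_jz_{j'}$, unless it is already present. Every $z_j$ is now within distance $h$ of $z_0$. For each digit position, fewer than $b$ highway edges pass over any given gap between columns. So at most $hb=n^{O(1/D)}\cdot O(\log n)$ pass over it in total.

Every node is within distance $\lceil\ell/\lambda\rceil+3+h\le D/4+4$ of $z_0$, so the diameter is at most $D$. A cut that splits no tube consists of the edges joining some of the tubes to tube $0$. Hence the edge connectivity is $\lambda$ if $x_i=y_i=1$ for some $i$, and $\lambda+1$ otherwise.

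\paragraph{The simulation.}
Suppose an algorithm finishes in $t\le\ell/2-1$ rounds. Alice, who knows $x$, and Bob, who knows $y$, simulate it with public randomness. After round $i$, Alice knows the states of the nodes in columns at most $\ell-2-i$, and Bob those in columns at least $i+1$. This holds for $i=0$.

To simulate round $i+1$, Alice lacks only the messages sent into columns at most $\ell-3-i$ from columns at least $\ell-1-i$. These travel on at most $hb$ highway edges. Bob knows the senders' states, since $\ell-1-i\ge i+1$, and sends her the messages. The other direction is symmetric.

After $O(t\,hb\log n)$ bits of communication, Alice knows the output of $z_0$. Theorem~\ref{thm:disj} gives $t=\Omega(\ell/(hb\log n))$. This bound also holds trivially if $t>\ell/2-1$, and it is the second term of the theorem.

For the term $\Omega(D)$, take one tube with $\lfloor D/4\rfloor$ columns. Attach one more clique of size $s$ to its last column by $\lambda$ or $\lambda+1$ edges, and add the leftover nodes to its first clique. A node of the first column needs $\Omega(D)$ rounds to distinguish the two graphs.

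For weighted graphs take $s=1$, so that tubes are paths, and give their edges weight $\lambda+1$. Merge parallel edges between tubes by adding their weights. Attach leftover nodes to $z_0$ by edges of weight $\lambda+1$. The arguments are unchanged. \qed

\section{Open Problems}

Our bounds leave a gap of $n^{O(1/D)}$ when the diameter is very small. For MST, the exponent of $n$ is known to depend on $D$ when $D$ is constant. We do not know the corresponding exponents for edge connectivity.

Our algorithm is randomized, and the clustering relies on the open cells being independent of the min-cut. Is there a deterministic algorithm with $\poly(\lambda,D,\log n)$ rounds?

It is also natural to ask whether the clustering helps with minimum $s$--$t$ cuts of small value. Theorem~\ref{thm:trees}(a) protects any fixed small cut, but the tree packing argument needs the cut to be a global minimum.

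\appendix
\section{Omitted Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:overlay}]
In one \emph{step} of $\tO(1+q\tau)$ rounds, every node can learn the minimum of the values held by its overlay neighbors and itself. In $h$ steps each component elects its smallest ID as leader. In $h$ more, every node learns its overlay distance from the leader.

A node at distance $i\ge1$ chooses an edge of $E_0$, or one of the $q$ partitions, that connects it to a node at distance $i-1$. If it chooses a partition, its parent is the node of smallest ID at distance $i-1$ in its part.

Now aggregate towards the leader for $i=h,\dots,1$. The nodes at distance $i$ that chose the same part have the same parent. One aggregation per partition and one message per edge therefore deliver all their partial sums, each exactly once. Finally, $h$ steps spread the result from the leader.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:packing}]
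Let $\lambda_H$ be the edge connectivity of $H$, and let $C_H$ be the set of copies in $H$ that cross the fixed min-cut. By Theorem~\ref{thm:karger}, w.h.p.\ $\lambda_H\ge0.9q\lambda>0$ and $|C_H|\le1.1q\lambda=O(\log n)$. In particular $H$ is connected.

Give each copy the length $1.1^{\mathrm{load}}$, and let $\Phi$ be the total length. An MST of $H$ has length at most $2\Phi/\lambda_H$. To see this, let $\theta\ge0$, and suppose the copies of length at most $\theta$ form $c\ge2$ components. Then the MST has $c-1$ edges longer than $\theta$, while $H$ has at least $c\lambda_H/2$. Integrating over $\theta$ gives the bound.

The copies whose loads increase in an iteration form a subset of an MST of $H$. So each iteration multiplies $\Phi$ by at most $1+0.2/\lambda_H$. Initially $\Phi\le\poly(n)$. After $r$ iterations, every load is therefore at most $O(\log n)+0.2r/(\lambda_H\ln1.1)$. The numbers of crossing edges in $F_1,\dots,F_r$ add up to the total load on $C_H$, which is at most
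\[
O(\log^2n)+\frac{11}9\cdot\frac{0.2}{\ln1.1}\,r\ \le\ O(\log^2n)+2.6\,r.
\]
This is less than $3r$ when $r$ is a large enough multiple of $\log^2n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stars}]
We follow \cite{AEG22}. Each node becomes a center with probability $\min\{1,c_3\ln n/\delta\}$, for a large constant $c_3$. Every other node joins a uniformly random neighboring center, or stays alone if there is none. If the probability is $1$, there is nothing to prove. Otherwise, Chernoff bounds show that w.h.p.\ there are $O(n\log n/\delta)$ centers and every node has one as a neighbor.

Fix a min-cut and suppose $\lambda<\delta$. Both sides then have at least two nodes. So at most half of the edges of any node cross the cut, since otherwise moving that node would give a smaller cut.

Let $\pi_v$ be the fraction of the neighboring centers of $v$ that lie across the cut, or zero if $v$ has no neighboring center. By Chernoff bounds, w.h.p.\ all $\pi_v\le2/3$. By symmetry, $\mathbb E[\pi_v]$ is at most the fraction of the edges of $v$ that cross. Hence $\mathbb E[\sum_v\pi_v]\le2\lambda/\delta\le2$, and $\sum_v\pi_v\le4$ with probability at least $1/2$.

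Given the centers, the nodes choose independently. We have $1-\pi\ge3^{-3\pi/2}$ for $0\le\pi\le2/3$. So when both bounds hold, no chosen edge crosses with probability at least $\prod_v(1-\pi_v)\ge3^{-6}$.
\end{proof}

\end{document}
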